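# Interval Selection with Long Chains of Swaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the job interval selection problem, each job lists the time intervals in which it may run, and one machine must run as many jobs as possible. Chuzhoy, Ostrovsky and Rabani (FOCS'01) approximated the problem within $e/(e-1)+\epsilon\approx1.582$. Later improvements require every job to have a single time window on identical machines. Can $e/(e-1)$ be beaten in general?

We show that it can.

- For *job interval selection*, we give a deterministic polynomial-time $(3/2+\epsilon)$-approximation. It also applies to non-preemptive throughput maximization on *unrelated machines*.
- If no interval lies strictly inside another, the ratio is $4/3+\epsilon$.
- The ratio $3/2+\epsilon$ extends to arbitrary *chordal* conflict graphs.

The algorithm joins one-for-one swaps into chains of logarithmic length. We also prove a locality gap of $3/2$, which holds even for much larger swaps.

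## 1 Introduction

An overloaded machine has to turn some jobs away, and a basic goal is to serve as many as it can. Often a job can be served in several unrelated ways: quickly in the morning, slowly in the evening, or on another machine altogether. *How well can we choose among such alternatives when they have no structure at all?*

Formally, the *job interval selection problem* (JISP) has $n$ jobs, each with a list of *windows* $(r,d,p)$. These are nonnegative integers written in binary, with $p\ge1$. A window makes the interval $[t,t+p)$ *admissible* for its job, for every integer $t\in[r,d-p]$. A *schedule* is a set of pairwise disjoint admissible intervals belonging to distinct jobs. We seek a schedule of maximum size $\mathsf{Opt}$. The usual formulation, with explicitly listed intervals, is the case $d-r=p$.

The problem is APX-hard, and the greedy algorithm is a $2$-approximation [Spi99]. Chuzhoy, Ostrovsky and Rabani [COR06] obtained $e/(e-1)+\epsilon$ by cutting the time axis into blocks and sampling a schedule for each block from a configuration LP. Their loss comes from jobs that are sampled more than once. To our knowledge, this ratio has not been improved since 2001, and it is still the one used in current applications [DHM+26].

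Our argument loosely resembles the way Gupta, Krishnaswamy, Kumar and Segev [GKKS09] round the flow-time LP with outliers. When profits are all equal, one job can be traded for another at no loss. They observe that trades between neighboring jobs are not enough, so they trade across a whole window of jobs. They bound the damage by a charging argument in which each point in time pays for at most one job per class. We trade whole intervals rather than LP mass. No lemma of theirs is needed, and our tools come from [COR06] and from local search for set packing.

### 1.1 Our results

**Interval selection.** Our main result is proved in Section 3.

**Theorem 1.1.** *For every fixed $\epsilon>0$, JISP has a deterministic polynomial-time $(3/2+\epsilon)$-approximation algorithm. On proper instances the ratio is $4/3+\epsilon$.*

An instance is *proper* if it has no two admissible intervals $[s,e)$ and $[s',e')$ with $s<s'$ and $e'<e$. This holds, for example, when all lengths are equal.

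**Unrelated machines.** Placing the time axes of several machines end to end gives a JISP instance, so we obtain the following.

**Corollary 1.2.** *Consider any number of unrelated machines, with machine-dependent release dates, deadlines and processing times. The maximum number of jobs that can be completed on time without preemption can be approximated within $3/2+\epsilon$ in polynomial time. In particular, this holds for the maximum generalized assignment problem with unit profits.*

**Chordal graphs.** Suppose that the vertices of a graph are partitioned into jobs, and a schedule is an independent set with at most one vertex per job. On chordal graphs the greedy approach gives ratio $2$ (see [AADK00]). Section 3.6 proves the following.

**Theorem 1.3.** *On chordal graphs, this problem has a deterministic polynomial-time $(3/2+\epsilon)$-approximation algorithm for every fixed $\epsilon>0$.*

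All these results are for unit profits, and the exponent of the running time grows quickly with $1/\epsilon$. Theorem 3.1 shows that $3/2$ is the limit of local search of this kind. It is not a hardness result.

### 1.2 Related work

**Throughput maximization.** When each job has one window and the machines are identical, Im, Li and Moseley [ILM20] broke the $e/(e-1)$ barrier. Armbruster, Grandoni, Tinguely and Wiese [AGTW26] then reached $4/3+\epsilon$. After further work by Tong and Xu [TX26], Cherniavskii et al. [CKK+26] reached $12/11+\epsilon$. These results do not cover arbitrary lists of intervals or unrelated machines. Beniaminy, Nutov and Ovadia [BNO07] extended the ratio of [COR06] to bounded profits. For generalized assignment, Feige and Vondrák [FV06] beat $e/(e-1)$ by a very small constant.

**Local search.** For $k$-set packing, swaps of constant size give ratio $k/2+\epsilon$ [HS89]. Swaps of logarithmic size, which go back to [BF94, Hal95], give $(k+1)/3+\epsilon$ [CGM13]. Sviridenko and Ward [SW13] and Cygan [Cyg13] used color coding [AYZ95] to find such swaps in polynomial time. In geometric local search, it is standard to exploit the sparsity of the graph between two solutions [CH12].

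**What is borrowed.** Stage I of our algorithm is the block decomposition of [COR06]. The peeling in Section 3.5 follows [CGM13, Cyg13], and Lemma 3.5 is a variant of a lemma in [Cyg13]. We prove the versions we need.

The set-packing theorems do not apply to JISP, because one interval may conflict with arbitrarily many disjoint ones. Our contribution is to show that the count in Lemma 2.1 can replace their degree bound, and that the blocks make the resulting swaps searchable in polynomial time.

## 2 Swaps and Conflicts

We begin with the count from which the ratio comes. Let $A$ and $O$ be schedules. Their *conflict graph* $G$ is bipartite with sides $A$ and $O$; an interval used by both schedules has one copy on each side. We join $a\in A$ and $o\in O$ if they overlap or belong to the same job.

For $X\subseteq O$, let $N(X)\subseteq A$ be its set of neighbors. *Swapping in* $X$ gives the schedule
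$$A[X]=(A\setminus N(X))\cup X,$$
and the *gain* of $X$ is $|X|-|N(X)|$.

**Lemma 2.1 (Charging).** *For all $A'\subseteq A$ and $O'\subseteq O$, the graph $G$ has at most $2|A'|+|O'|$ edges between $A'$ and $O'$. In a proper instance it has at most $3|A'|$.*

**Proof.** The pairs that share a job form a matching, so there are at most $|A'|$ of them.

Charge each overlapping pair to the member that ends first, breaking ties toward $A'$. If $[s,e)$ is charged, its partner contains the point $e-1$. At most one interval of the other schedule contains this point. Hence each interval is charged at most once, and there are at most $|A'|+|O'|$ overlapping pairs.

If an interval overlaps three disjoint intervals, the middle one lies strictly inside it. So a proper instance has at most $2|A'|$ overlapping pairs. ∎

## 3 Maximizing the Number of Scheduled Jobs

### 3.1 A Locality Gap

We first show what swaps cannot do.

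**Theorem 3.1 (Locality Gap).** *For every $\delta>0$ there are arbitrarily large instances with a schedule $A$ such that $\mathsf{Opt}\ge(3/2-\delta)|A|$, and every larger schedule has more than $n^{1/7}$ intervals outside $A$.*

**Proof.** Fix an integer $s>1/\delta$, and let $M$ be a large multiple of $s$. Put $m=M/s$ and $\tau=\lfloor M^{1/6}\rfloor$. Color the *units* $1,\dots,M$ independently and uniformly with $m$ colors.

Call a nonempty set $W$ of at most $\tau$ units *bad* if it has fewer than $|W|-2r$ colors, where $r$ is its number of maximal runs of consecutive units. There are at most $(M\tau)^r$ candidate sets with $r$ runs. In a bad set, at least $2r$ units repeat the color of an earlier unit of the set, which has probability at most $(\tau^2/m)^{2r}$. The expected number of bad sets is therefore at most
$$\sum_{r\ge1}(M\tau^5/m^2)^r\le\sum_{r\ge1}(s^2M^{-1/6})^r<1 .$$
Fix a coloring with no bad set.

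Unit $u$ has the following intervals, all shifted by $10u$. Here $u^+$ is the next unit with the same color as $u$.

| Interval | Position | Job |
|---|---|---|
| $a_u$ | $[0,2)$ | a new job |
| $a'_u$ | $[3,7)$ | a new job |
| $o_u$ | $[1,4)$ | a new job |
| $l_u$ (if $u^+$ exists) | $[4,5)$ | the job of $a_{u^+}$ |
| $o'_u$ (if $u\le M-2$) | $[6,11)$ | the job of $a'_{u+2}$ |

There are $n=3M$ jobs. The first two rows form a schedule $A$ of size $2M$. The other rows form a schedule $O$ of size at least $3M-m-2\ge(3/2-\delta)|A|$.

Each $o_u$ and each $l_u$ has exactly two neighbors in $A$. Viewed as edges on $A$, these intervals form vertex-disjoint paths, one for each color in use.

Take $X\subseteq O$ with $|X|\le\tau/3$. Let $U=\{u:o'_u\in X\}$ and $W=\bigcup_{u\in U}\{u,u+1,u+2\}$. The last two units of each run of $W$ are outside $U$. Since $W$ is not bad, it has at least $|U|$ colors.

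The set $N(X)$ meets every unit of $W$, so it meets at least $|U|$ of the paths. On each path that it meets, $N(X)$ has more vertices than $X$ has edges. Thus $|N(X)|\ge(|X|-|U|)+|U|=|X|$, and $X$ has no positive gain. Finally, $\tau/3\ge n^{1/7}$ for large $M$. ∎

### 3.2 The Plan and Its Obstacles

Let $A$ be our schedule and $O$ an optimal one. If we only know that each interval of $O$ has at least two neighbors, Lemma 2.1 gives $2|O|\le2|A|+|O|$, which is the greedy ratio of $2$.

Now regard each interval with exactly two neighbors as an edge on the vertex set $A$. Following such edges is a chain of one-for-one swaps. A set of edges that outnumbers its vertices has positive gain. If there is no such set, then all but $|A|$ intervals of $O$ have at least three neighbors. This gives $3|O|-|A|\le2|A|+|O|$, which is the ratio $3/2$.

Two obstacles remain. First, some intervals of $O$ have a single neighbor. We set these aside as substitutes for that neighbor.

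Second, the improving set may have logarithmic size, so we cannot enumerate it. Color coding can make jobs distinct, but it does not by itself make intervals disjoint. We therefore cut time into blocks that hold only a constant number of jobs. We then show that some improving set can be checked through a constant-size window that slides over a list of blocks.

### 3.3 Notation and Constants

Fix an integer $q\ge8$, to be chosen in terms of $\epsilon$. Let $\rho=3/2$, or $\rho=4/3$ if the instance is proper. Put
$$K=4q^q,\qquad R=(K+2)^{2q},\qquad \Gamma=2KR^2 .$$
Let $\beta$ be the least integer with $(3/2)^{\beta-3}\ge48q\Gamma$, and put
$$w=6qR\beta,\qquad L=6qR\,\lceil3+2\log_2n\rceil .$$
Thus $L=O(\log n)$, and the other quantities are constants.

A *block* is a range of time. A set of jobs *fits* in a block if all of them can be scheduled inside it together. For at most $K$ jobs this can be tested in polynomial time: try every order, and finish each job as early as possible.

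### 3.4 The Algorithm

The algorithm has two stages. Stage I fixes part of the schedule and leaves an instance with small blocks. Stage II runs local search on that instance.

#### 3.4.1 Stage I: Blocks

**Lemma 3.2.** *In polynomial time we can find a schedule $S$, a set of jobs not used by $S$, and a family of disjoint blocks that avoid the intervals of $S$, with the following properties. Let the residual instance consist of these jobs and of their admissible intervals that lie inside one of these blocks. Then:*

1. *every residual schedule has at most $K$ intervals in each block;*
2. *the residual optimum $\mathsf{Opt}'$ satisfies $|S|+\mathsf{Opt}'\ge(1-7/q)\,\mathsf{Opt}$.*

The proof is in Appendix A.1. From here on, schedules refer to the residual instance. We write $A_b$ for the part of $A$ in block $b$.

#### 3.4.2 Stage II: Chains

A *chain* for $A$ is a sequence $(b_1,C_1),\dots,(b_\ell,C_\ell)$, with $\ell\le L$, that satisfies two conditions.

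- **(C1)** The $b_i$ are distinct blocks. The $C_i$ are pairwise disjoint, possibly empty, sets of jobs, and $C_i$ fits in $b_i$.
- **(C2)** If $A$ schedules a job of $C_i$, then it does so in a block $b_{i'}$ with $|i-i'|\le w$.

To *apply* the chain, replace each $A_{b_i}$ by a schedule of $C_i$ inside $b_i$. By (C2), the old interval of every inserted job is removed, so the result is a schedule. The chain is *improving* if $\sum_i(|C_i|-|A_{b_i}|)>0$.

> **Algorithm 1: Interval Selection**
>
> 1. Compute $S$ and the residual instance by Lemma 3.2, and set $A:=\emptyset$.
> 2. While $A$ has an improving chain, apply one.
> 3. Return $S\cup A$.

**Lemma 3.3.** *In deterministic polynomial time we can find an improving chain or decide that none exists.*

**Proof.** We use the following result of Naor, Schulman and Srinivasan [NSS95]. Given a set $\mathcal U$ and an integer $\kappa$, one can construct in time $2^{O(\kappa)}\mathrm{poly}(|\mathcal U|)$ a family of colorings $\mathcal U\to\{1,\dots,\kappa\}$ such that every subset of size at most $\kappa$ gets distinct colors under some member.

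Let $\mathcal U$ consist of the blocks and the jobs, and let $\kappa=(K+1)L=O(\log n)$. A chain involves at most $\kappa$ elements of $\mathcal U$. So it suffices to search, for each coloring and each $\ell\le L$, among the sequences in which all occurrences of blocks and jobs have distinct colors.

An *entry* is a pair $(b,C)$ such that $C$ fits in $b$. Since $|C|\le K$, there are polynomially many entries. Any sequence of entries with distinct colors satisfies (C1).

Treat the positions outside $\{1,\dots,\ell\}$ as blank, and run a dynamic program over $i=1,\dots,\ell+w$. A state records the contents of the last $2w$ positions and the set of colors used so far. Its value is the largest partial sum of the terms $|C|-|A_b|$.

When we fill position $i$, we check that its colors are distinct and unused. We also check (C2) for position $i-w$, which involves only positions $i-2w,\dots,i$. The number of states is $2^\kappa$ times a polynomial, and hence is polynomial. ∎

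### 3.5 Analysis for Stage II

**Lemma 3.4.** *If $\mathsf{Opt}'>(\rho+2/q)|A|$, then $A$ has an improving chain.*

We need one fact about graphs, which is proved in Appendix A.2.

**Lemma 3.5.** *Let $H$ be a loopless multigraph with $\nu\ge1$ vertices and at least $(1+1/q)\nu$ edges. Suppose that some pairs of edges clash, and that each edge clashes with at most $\Gamma$ others. Then there are disjoint edge sets $F_1,\dots,F_T$, with $T\le3+2\log_2\nu$, such that:*

1. *$|F_i|\le6q$ for every $i$;*
2. *if an edge of $F_i$ clashes with an edge of $F_{i'}$, then $|i-i'|<\beta$;*
3. *$\bigcup_iF_i$ has more edges than incident vertices.*

**Proof of Lemma 3.4.** Let $O$ be an optimal residual schedule, and let $G$ be the conflict graph of $A$ and $O$. By Lemma 3.2, all degrees in $G$ are at most $K+1$.

**Substitutes.** Start with $A^0=A$ and $O^0=O$. For $i=0,\dots,q-1$, let $D_i$ be the set of $a\in A^i$ for which some $o\in O^i$ has $N(o)\cap A^i=\{a\}$. Choose one such $o$ as the *substitute* $\sigma(a)$, and put
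$$A^{i+1}=A^i\setminus D_i,\qquad O^{i+1}=O^i\setminus\sigma(D_i).$$
The map $\sigma$ is injective. The sets $D_i$ are disjoint, so $|D_h|\le|A|/q$ for some $h<q$. Write $A^*=A^h$ and $O^*=O^h$. Then
$$|O^*|-|A^*|=|O|-|A|. \tag{1}$$

Call the members of $A\setminus A^*$ *replaceable*. If $a\in D_i$ is replaceable, then every neighbor of $\sigma(a)$ other than $a$ lies in $D_0\cup\dots\cup D_{i-1}$.

For $X\subseteq O^*$, let $\overline X$ be the smallest superset of $X$ that contains $\sigma(a)$ for every replaceable $a\in N(\overline X)$. This operation commutes with unions. The added intervals have no neighbors in $A^*$, and $\sigma$ is a bijection from the replaceable members of $N(\overline X)$ onto them. Therefore
$$|\overline X|-|N(\overline X)|=|X|-|N(X)\cap A^*|. \tag{2}$$

**Footprints.** The *footprint* of $o\in O^*$ is the set of blocks that contain a member of $\overline{\{o\}}\cup N(\overline{\{o\}})$. Successive substitutes come from strictly earlier rounds, so all these members are within distance $2q$ of $o$ in $G$.

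A ball of radius $2q$ in $G$ has at most $R$ vertices, and a block holds at most $2K$ vertices of $G$. Hence each footprint has at most $R$ blocks, and each block lies in at most $2KR$ footprints. Say that two members of $O^*$ *clash* if their footprints intersect. Each member clashes with at most $\Gamma$ others.

**A set with positive gain.** We claim that there are disjoint sets $F_1,\dots,F_T\subseteq O^*$, with $T\le3+2\log_2n$, that have properties 1 and 2 of Lemma 3.5 and whose union $X$ satisfies $|X|>|N(X)\cap A^*|$.

Suppose that some member of $O^*$ has no neighbor in $A^*$, or that two members have the same unique neighbor there. Then take $T=1$, and let $F_1$ consist of that member or those two members.

Otherwise, let $n_k$ be the number of members of $O^*$ with exactly $k$ neighbors in $A^*$. We have $n_0=0$ and $n_1=|D_h|\le|A|/q$. There are at least $3|O^*|-n_2-2n_1$ edges between $A^*$ and $O^*$, so Lemma 2.1 gives
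$$3|O^*|-n_2-2n_1\le2|A^*|+|O^*| .$$
By (1) and the hypothesis with $\rho=3/2$,
$$n_2\ \ge\ 2(|O|-|A|)-2n_1\ >\ (1+2/q)|A| .$$
In a proper instance the edge bound is $3|A^*|$. With $\rho=4/3$, we again get
$$n_2\ \ge\ 3(|O|-|A|)-2n_1\ >\ (1+2/q)|A| .$$

Let $H$ be the multigraph on $A^*$ in which each of these $n_2$ intervals is an edge joining its two neighbors. Lemma 3.5 applies to $H$ and gives the claim.

**From the set to a chain.** By (2), the schedule $A'=A[\overline X]$ is larger than $A$. Let $B_i$ be the union of the footprints of the members of $F_i$. Then $|B_i|\le6qR$, and $B_i\cap B_{i'}=\emptyset$ whenever $|i-i'|\ge\beta$. The schedules $A$ and $A'$ agree outside $\bigcup_iB_i$.

Define the *rank* of a block $b\in\bigcup_iB_i$ as the least $i$ with $b\in B_i$. List these blocks in order of rank, and pair each with the set of jobs that $A'$ runs in it. The list has length at most $6qRT\le L$ and satisfies (C1).

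To verify (C2), consider a job that runs in $b$ under $A'$ and in $b'\ne b$ under $A$. Its new interval lies in $\overline{F_i}$ for some $i$, so its old interval lies in $N(\overline{F_i})$. Hence $b,b'\in B_i$, and both ranks lie in $(i-\beta,i]$. The blocks with such ranks are consecutive in the list, and there are at most $6qR\beta=w$ of them.

The list is therefore a chain. It is improving because $|A'|>|A|$. ∎

**Proof of Theorem 1.1.** Algorithm 1 applies at most $n$ chains, so it runs in polynomial time by Lemmas 3.2 and 3.3. Its output is a schedule. By Lemmas 3.4 and 3.2,
$$|S|+|A|\ \ge\ \frac{|S|+\mathsf{Opt}'}{\rho+2/q}\ \ge\ \frac{1-7/q}{\rho+2/q}\,\mathsf{Opt}.$$
A sufficiently large $q=O(1/\epsilon)$ gives the ratio $\rho+\epsilon$. ∎

### 3.6 Chordal Conflict Graphs

We now prove Theorem 1.3. Read "vertex" for "interval" and "adjacent" for "overlapping". Blocks are now disjoint vertex sets with no edges between them. Sections 3.4 and 3.5 use the time axis in only three places.

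- **Lemma 2.1.** Two independent sets induce a bipartite chordal graph, which is a forest. So there are again at most $|A'|+|O'|$ adjacent pairs, and the bound $2|A'|+|O'|$ holds.
- **Testing whether at most $K$ jobs fit in a block.** This can be done by enumeration.
- **Lemma 3.2.** Appendix A.3 proves it for chordal graphs. There the blocks contain no vertex of $S$ and no neighbor of $S$.

The rest of the proof is unchanged, with $\rho=3/2$. ∎

## Appendix A: Proofs from Section 3

### A.1 Proof of Lemma 3.2: The Blocks

Let $J_0$ be the set of all jobs, and let the partition $\mathcal P_0$ consist of one block covering the whole time horizon. We run rounds $i=1,\dots,q+1$.

Round $i$ treats the blocks of $\mathcal P_{i-1}$ one at a time. In each block, start with an empty *batch* and with $t$ at the left end. A job is *available* if it belongs to $J_{i-1}$, has not been committed in this round, and is not in the current batch. Repeat the following steps as long as possible.

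1. Among the admissible intervals of available jobs that lie in the block and start at $t$ or later, pick one that ends first. Add it to the batch and move $t$ to its right end.
2. If the batch now has $q^i$ intervals, *commit* it, cut the block at $t$, and start an empty batch.

When no pick is possible, discard the incomplete batch.

Let $S_i$ be the schedule formed by the committed intervals, let $J_i\subseteq J_{i-1}$ be its set of jobs, and let $\mathcal P_i$ be the refined partition. Each block of $\mathcal P_i$ has one batch, either committed or discarded. Round $i$ makes at most $|J_i|/q^i\le\mathsf{Opt}/q^i$ cuts.

**Claim A.1.** *Inside any block of $\mathcal P_i$, a schedule has at most $4q^i$ intervals of jobs outside $J_i$.*

**Proof.** The partitions are nested, and $\sum_{k\le i}2q^k\le4q^i$. So it suffices to prove the bound $2q^i$ for the jobs of $J_{i-1}\setminus J_i$.

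At most $q^i$ of these jobs appear in the block's batch. Any other such job was available throughout the construction of the batch. Let $[s,e)$ be its interval in the schedule.

Consider the last value $t\le s$ reached in this block. The interval $[s,e)$ was a candidate at that moment, so the next pick ended in $(s,e]$. Disjoint intervals yield different picks, so there are at most $q^i$ of them. ∎

The sets $J_1\supseteq\dots\supseteq J_{q+1}$ are nested and $|J_1|\le\mathsf{Opt}$. Choose $r\in\{1,\dots,q\}$ minimizing $|J_r\setminus J_{r+1}|$, so that this number is at most $\mathsf{Opt}/q$.

Output $S=S_{r+1}$, the jobs outside $J_r$, and the blocks of $\mathcal P_r$ that contain no interval of $S$. Property 1 follows from Claim A.1, since $4q^r\le K$.

For property 2, take an optimal schedule and remove the following intervals in turn.

- Those not contained in a block of $\mathcal P_r$. Each has a cut in its interior, so there are at most $\sum_{i\ge1}\mathsf{Opt}/q^i\le2\,\mathsf{Opt}/q$.
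- Those whose job is in $J_r$. There are at most $|S|+\mathsf{Opt}/q$.
- Those in a block of $\mathcal P_r$ that is used by $S$. There are at most $|S|/q^{r+1}$ such blocks, so Claim A.1 bounds this loss by $4|S|/q\le4\,\mathsf{Opt}/q$.

What remains is a residual schedule of size at least $(1-7/q)\,\mathsf{Opt}-|S|$. ∎

### A.2 Proof of Lemma 3.5: A Short, Narrow Subgraph

**Reduction to minimum degree three.** Choose a minimal nonempty vertex set $U$ that spans at least $(1+1/q)|U|$ edges. By minimality, every nonempty $Z\subsetneq U$ is incident to more than $(1+1/q)|Z|$ edges of $H[U]$. In particular, all degrees in $H[U]$ are at least two. Some degree is at least three, because the average degree exceeds two.

A connected set $Z$ of degree-two vertices is incident to at most $|Z|+1$ edges, so $|Z|<q$. It cannot form a cycle component, since it would then be incident to only $|Z|$ edges.

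Thus $H[U]$ is a subdivision of a multigraph $H^*$ of minimum degree at least three, where loops are allowed and count twice. We call the edges of $H^*$ *threads*. Each thread consists of at most $q$ edges of $H$. Two threads clash if they contain clashing edges, so each thread clashes with at most $q\Gamma$ others.

**Growing a tree.** Pick a root in $H^*$, and let $V_0$ consist of the root. In stage $1$, select three half-edges at the root. In stage $i\ge2$, select two half-edges at each vertex of $V_{i-1}$, avoiding the half-edge by which that vertex was first reached.

Process the selected half-edges one at a time. Skip a half-edge if its thread is already accepted, or if its thread clashes with a thread accepted in stage $i-\beta$ or earlier. Otherwise *accept* the thread. If its other end has not been reached before, put that end in $V_i$; if it has, call the thread *closing*. Stop at the second closing thread.

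The accepted threads that are not closing form a tree. Any two accepted threads that clash were accepted fewer than $\beta$ stages apart.

**The process stops early.** Write $v_i=|V_i|$, and consider the stages that are completed before the process stops. Each selected half-edge yields a new vertex, belongs to the one closing thread, or is skipped because of a clash. Let $c_i$ and $z_i$ count the last two kinds in stage $i$. Then
$$v_1=3-c_1,\qquad v_i=2v_{i-1}-c_i-z_i\ \ (i\ge2),\qquad \sum_ic_i\le2 .$$
For $i\le\beta$ we have $z_i=0$, and therefore $v_i\ge2^{i-1}$.

We show by induction that $v_i\ge\frac32v_{i-1}$ for $i\ge4$. For $i\le\beta$, this follows from $c_i\le2\le v_{i-1}/2$.

For $i>\beta$, put $k=i-\beta+2$, so that $3\le k\le i-1$. By induction, and since $v_k\ge4$, the number of threads accepted in stages up to $i-\beta$ is at most
$$1+v_1+\dots+v_k\ \le\ 10+3v_k\ \le\ 6v_k\ \le\ 6\,(2/3)^{\beta-3}\,v_{i-1}.$$
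Each of these threads causes at most $2q\Gamma$ half-edges to be skipped. The choice of $\beta$ then gives $z_i\le v_{i-1}/4$. Also $v_{i-1}\ge v_\beta\ge8$, so $c_i\le v_{i-1}/4$. This completes the induction.

Every completed stage $i\ge3$ therefore satisfies $\nu\ge v_i\ge4(3/2)^{i-3}\ge(3/2)^i$. So the process stops in some stage $T\le3+2\log_2\nu$.

**The output.** Keep the two closing threads, together with the tree paths from their at most four ends to the root. This subgraph is a tree plus two threads, so it has one more thread than vertices. Expanding the threads into paths preserves this difference.

Let $F_i$ consist of the edges of $H$ on the kept threads that were accepted in stage $i$. Each of the four paths has at most one thread per stage, so $|F_i|\le6q$. Property 2 holds because it holds for all accepted threads. ∎

### A.3 Lemma 3.2 for Chordal Graphs

A chordal graph $Q$ has a vertex order, computable in polynomial time, in which each vertex forms a clique with its later neighbors [RTL76]. This property is inherited by induced subgraphs. We construct induced subgraphs $Q=Q_0\supseteq Q_1\supseteq\cdots$, and let $\mathcal P_i$ be the set of components of $Q_i$.

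In round $i$, let $N^+[v]$ be the clique formed by $v$ and its later neighbors in $Q_{i-1}$. Let $Z(v)$ be the component of $v$ in the subgraph of $Q_{i-1}$ induced by $v$ and the earlier vertices. We use the following fact.

> $(\ast)$ If $u$ is later than $v$ and has a neighbor in $Z(v)$, then $u\in N^+[v]$.

To see this, take a shortest path from $v$ to $u$ with its interior in $Z(v)$. If the interior were nonempty, the two path-neighbors of its earliest vertex would be adjacent, giving a shorter path.

Round $i$ treats the components of $Q_{i-1}$ one at a time. It scans all vertices of the component in order, including those deleted during the round. At vertex $v$ it does the following.

1. *Pick* $v$ if it is not deleted, it has no picked neighbor, and its job lies in $J_{i-1}$ and is not used by another current pick of this round, committed or not.
2. If $Z(v)$ contains at least $q^i$ uncommitted picks, commit them and delete $N^+[v]$.

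At the end of a component, fewer than $q^i$ picks are uncommitted, and we discard them. Let $S_i$ be the set of committed picks, let $J_i$ be their jobs, and let $Q_i$ be induced by the undeleted vertices. The round deletes at most $|J_i|/q^i$ cliques, and each clique contains at most one vertex of any schedule.

**Proof of Claim A.1 in this setting.** Let $Y$ be a component of $Q_i$, with last vertex $y$. Consider the jobs of $J_{i-1}\setminus J_i$. Fewer than $q^i$ of them had a pick discarded in the component of $Q_{i-1}$ that contains $Y$.

For any other such job, each of its vertices in $Y$ was refused because of an earlier picked neighbor $p$. That vertex lies in $N^+[p]$, and $p\in Z(y)$.

Such a pick $p$ was not committed at a step $v$ before $y$. Suppose it was, and take a path from $p$ to $y$ whose vertices other than $p$ lie in $Y$. The first vertex of the path that is later than $v$ has a neighbor in $Z(v)$. By $(\ast)$ it was deleted, which contradicts its membership in $Y$.

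Since $y$ was not deleted, there are fewer than $q^i$ such picks $p$. Each clique $N^+[p]$ holds at most one vertex of a schedule. So a schedule has at most $2q^i$ vertices in $Y$ with jobs in $J_{i-1}\setminus J_i$, and Claim A.1 follows as before.

The choice of $r$ and the accounting in Appendix A.1 now apply, with deleted cliques in place of cuts. ∎
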